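\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\def\fA{{\mathfrak A}}\def\fS{{\mathfrak S}}\def\fF{{\mathfrak F}}\def\fB{{\mathfrak B}}
\def\bP{{\mathbb P}}\def\bQ{{\mathbb Q}}\def\bZ{{\mathbb Z}}\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}\def\bK{{\mathbb K}}
\def\cO{{\mathcal O}}\def\cM{{\mathcal M}}\def\cF{{\mathcal F}}
\def\Cr{\mathrm{Cr}}\def\Br{\mathrm{Br}}\def\Am{\mathrm{Am}}\def\Cl{\mathrm{Cl}}
\def\Pic{\mathrm{Pic}}\def\Aut{\mathrm{Aut}}\def\Ext{\mathrm{Ext}}\def\Sym{\mathrm{Sym}}
\def\PGL{\mathsf{PGL}}\def\rk{\operatorname{rk}}
\newcommand{\rp}[1]{\mathbf{#1}}

\begin{document}
\title{$\fA_6$-equivariant geometry of rational threefolds}
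\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the subgroups of the space Cremona group isomorphic to $\fA_6$, up to conjugation. Five classes come from Fano threefolds. The others come from conic bundles, and are in bijection with an explicit uncountable group of Brauer classes. We also show that $\fS_6$ has exactly six conjugacy classes, as conjectured by Fuentes.
\end{abstract}
\maketitle

\section{Introduction}

Conjugacy classes of finite subgroups of the Cremona group $\Cr_n(\bC)$ correspond to actions on rational $n$-folds, up to equivariant birational equivalence. For surfaces, they are described in \cite{DI}. For threefolds, much of the work has concerned simple non-abelian groups. By \cite{Pro12}, those which occur are
$$
\fA_5,\quad \mathsf{PSL}_2(\bF_7),\quad \fA_6,\quad \fA_7,\quad \mathsf{SL}_2(\bF_8),\quad \mathsf{PSp}_4(\bF_3).
$$
The last three act on no rational surface, and account for four conjugacy classes \cite{Pro12,CS14}. For none of the first three has the set of conjugacy classes been known. In the case of $\fA_5$, Krylov \cite{Kry} found continuous families. Pinardin and Zhang \cite{PZ} proved that the two fixed-point free $\fA_5$-actions on a smooth quadric threefold are solid and not projectively linearizable.

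Both actions of \cite{PZ} are restrictions of a single action of $\fA_6$, the group studied here. Cheltsov and Shramov exhibited five conjugacy classes of $\fA_6$ in $\Cr_3(\bC)$. They named conic bundles as the main obstacle to a classification, and raised the possibility that every rational $\fA_6$-conic bundle is equivariantly birational to $\bP^2\times\bP^1$ \cite[Section 1]{CS14}. The classes were expected to have no moduli \cite[Section 1]{Kry}. A second obstacle is that singular Fano threefolds are not classified. Recently, Fuentes \cite{Fue} treated the extensions $\PGL_2(\bF_9)$ and $M_{10}$ of $\fA_6$, and conjectured that $\fS_6$ has exactly six conjugacy classes. We determine all conjugacy classes of $\fA_6$ and of $\fS_6$.

The ground field is $\bC$, and $G=\fA_6$. Actions on threefolds are faithful. Two actions are called \emph{$G$-birational} if a birational map intertwines them up to an automorphism of the group. An action is \emph{$G$-solid} if it is not $G$-birational to a $G$-Mori fibre space with a base of positive dimension. There are two kinds of models.

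\begin{enumerate}
\item \emph{Fano threefolds.} The group $\fS_6$ acts on $\bP^3$ through a spin representation. Put $p_j=x_1^j+\dots+x_6^j$. Then $\fS_6$ also acts, by permuting $x_1,\dots,x_6$, on
\begin{equation}\label{eq:list}
\begin{aligned}
X_2&=\{p_1=p_2=0\}\subset\bP^5,\\
X_3&=\{p_1=p_3=0\}\subset\bP^5,\\
X_4(t)&=\{p_1=0,\ p_4=tp_2^2\}\subset\bP^5,\qquad t\in\bC\setminus\{\tfrac14\},\\
X_4(\infty)&=\{p_1=p_2=0,\ p_4=y^2\}\subset\bP(1^6,2),\\
X_6(u,v)&=\{p_1=0,\ p_2=ux_0^2,\ p_3=vx_0^3\}\subset\bP^6,\qquad (u,v)\ne(0,0).
\end{aligned}
\end{equation}
Here $X_3$ is the Segre cubic and $X_4(\frac12)$ is the Burkhardt quartic, with 45 nodes. The quartics $X_4(\frac16)$ and $X_4(\frac7{10})$ have 40 and 36 nodes.

\item \emph{Conic bundles.} Fix the Valentiner action of $G$ on $\bP^2$, and put $\bK=\bC(\bP^2)$ and $k=\bK^G$. Each $\alpha\in\Br(k)[2]$ is the class of a unique conic $C_\alpha$ over $k$, since period equals index over $k$ \cite{dJ}. Let $Y_\alpha$ be a smooth projective $G$-threefold with function field $\bK(C_\alpha)$, where $G$ acts through $\bK$. For instance, $Y_0=\bP^2\times\bP^1$. Put
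$$
\fB=\ker\big(\Br(k)[2]\to\Br(\bK)\big)=H^2(G,\bK^\times)[2].
$$
\end{enumerate}

We can now state the classification.

\begin{theo}\label{theo:A6}
Every rational threefold with a $G$-action is $G$-birational to exactly one of
$$
\bP^3,\quad X_2,\quad X_3,\quad X_4(\tfrac12),\quad X_4(\tfrac16),\quad Y_\alpha\ \ (\alpha\in\fB).
$$
All these threefolds are rational, so they represent the conjugacy classes of $\fA_6$ in $\Cr_3(\bC)$.
\end{theo}

The group $\fB$ is described by residues in Lemma~\ref{lemm:res}. It is uncountable, and Example~\ref{exam:moduli} gives continuous families. Thus both expectations recalled above fail.

\begin{theo}\label{theo:S6}
There are exactly six conjugacy classes of subgroups of $\Cr_3(\bC)$ isomorphic to $\fS_6$. They are given by
$$
\bP^3,\quad X_2,\quad X_3,\quad X_4(\tfrac12),\quad X_4(\tfrac16),\quad X_4(\tfrac7{10}).
$$
\end{theo}

Without the rationality assumption, we obtain:

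\begin{theo}\label{theo:RC}
Every rationally connected threefold with a $G$-action is $G$-birational to $\bP^3$, to a threefold in \eqref{eq:list}, or to $Y_\alpha$ for some $\alpha\in\Br(k)[2]$.
\end{theo}

Theorem~\ref{theo:A6} gives simple criteria for solidity and linearizability, in terms of fixed points and of the Amitsur group $\Am(X)\subset H^2(G,\bC^\times)=\bZ/6$.

\begin{coro}\label{coro:main}
For a smooth projective rational threefold $X$ with a $G$-action, the following conditions are equivalent:
\begin{itemize}
\item $X$ is $G$-solid,
\item a Sylow $3$-subgroup of $G$ fixes a point of $X$,
\item the order of $\Am(X)$ is prime to $3$.
\end{itemize}
The action is projectively linearizable if and only if $\Am(X)=\bZ/2$.
\end{coro}

We follow the general strategy of \cite{Pro12}, with two further ingredients. First, a non-Gorenstein point forces each of the 45 involutions of $G$ to fix a surface pointwise, and on a solid Fano threefold these surfaces are incompatible with Riemann--Roch. Second, a Gorenstein Fano threefold of large genus can be smoothed equivariantly for two suitable subgroups of $G$.

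The paper is organized as follows. Section~\ref{sect:prel} collects the tools. Section~\ref{sect:conic} treats conic bundles, and Sections~\ref{sect:nonGor} and~\ref{sect:Gor} treat Fano threefolds. Section~\ref{sect:irr} decides which of the latter are rational. The theorems are proved in Section~\ref{sect:proof}.

\section{Preliminaries}\label{sect:prel}

We use the equivariant minimal model program (MMP) as in \cite{Pro21}. For a finite group $\Gamma$, a \emph{$\Gamma$-Fano threefold} is a terminal Fano threefold $X$ with a $\Gamma$-action such that $\rk\Cl(X)^\Gamma=1$. The stabilizer of a subvariety $Z$ is $\Gamma_Z$.

The following facts can be read off from \cite{Atlas}. The 45 involutions of $G$ are conjugate. The proper subgroups of index less than 36 are
$$
\fA_5,\quad \fF_{36}=C_3^2\rtimes C_4,\quad \fS_4,\quad \fF_{18}=C_3^2\rtimes C_2,\quad \fA_4,
$$
of indices $6,10,15,20,30$. The first three are the maximal subgroups. In $\fF_{18}$, the involutions act on $C_3^2$ by inversion. Hence a faithful representation of $\fF_{18}$ has $C_3^2$-weights $\pm\chi_1,\pm\chi_2$ with $\chi_1,\chi_2$ independent, and its dimension is at least 4.

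We denote the irreducible representations of $G$ by their dimensions:
$$
\rp1,\ \rp5,\ \rp5',\ \rp8,\ \rp8',\ \rp9,\ \rp{10}.
$$
Here $\rp5$ is the standard one, and an outer automorphism exchanges it with $\rp5'$. The faithful irreducible representations of $2.G$ have dimensions 4, 8 and 10. Up to conjugation, $\PGL_4$ and $\PGL_5$ each contain one subgroup isomorphic to $G$, and its normalizer is $\fS_6$. There is no $G$-invariant quartic surface in $\bP^3$. Restricting characters gives:

\begin{lemm}\label{lemm:vectors}
Each irreducible representation of $G$ contains a nonzero vector fixed by a subgroup with $e$ involutions, as follows:
$$
\begin{array}{c|ccccc}
\text{representation}&\rp1&\rp5,\rp5'&\rp9&\rp8,\rp8'&\rp{10}\\\hline
\text{subgroup}&G&\fA_5&\fS_4&C_5\rtimes C_2&C_2^2\\
e&45&15&9&5&3
\end{array}
$$
\end{lemm}

The \emph{Amitsur group} of a normal projective $G$-variety $X$ is the birational invariant
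$$
\Am(X)=\ker\big(H^2(G,\bC^\times)\to H^2(G,\bC(X)^\times)\big).
$$
It consists of the obstructions to linearizing the classes in $\Cl(X)^G$; see \cite{BCDP}.

For terminal singularities and their baskets, we refer to \cite{Reid}. A point of index $r>1$ contributes at least one point of index $r$ to the basket. It contributes only one point exactly when it is a cyclic quotient singularity, and only points of index 2 when $r=2$. If $D$ is a $\bQ$-Cartier Weil divisor, then $rD$ is Cartier at a point of index $r$ \cite[Corollary 5.2]{Kaw88}. The group $G$ fixes no point on a terminal threefold \cite[Lemma B.2]{CS14}.

\begin{theo}[{\cite[Section 10]{Reid}}]\label{theo:RR}
Let $X$ be a terminal Fano threefold, let $L=-K_X$, and let $r_i$ be the indices in the basket. Then $L\cdot c_2(X)=24-\sum(r_i-1/r_i)$. If the basket consists of $N$ points of index $2$, then for $m\ge1$,
$$
h^0(mL)=\frac{m(m+1)(2m+1)}{12}L^3+2m+1-\frac N4\Big\lceil\frac m2\Big\rceil.
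$$
\end{theo}

The next statement is the Bogomolov inequality. Equality is excluded by \cite[Theorem 1.2]{GKP}, since it would make $X$ a quasi-\'etale quotient of an abelian variety.

\begin{theo}\label{theo:Bog}
Let $X$ be a terminal Fano threefold whose tangent sheaf is slope semistable with respect to $L=-K_X$. Then $L^3<3L\cdot c_2(X)$.
\end{theo}

\begin{theo}[{\cite{Nam,JR}}]\label{theo:Nam}
Let $X$ be a terminal Gorenstein Fano threefold. Then $\Ext^2(\Omega_X,\cO_X)=0$, and $X$ is smoothable. A smoothing $X'$ has the same Picard lattice as $X$, and
$$
|\mathrm{Sing}(X)|\le 20-\rho(X')+h^{1,2}(X').
$$
\end{theo}

\section{$\fA_6$-actions on conic bundles}\label{sect:conic}

In this section we classify the actions that are not solid.

\begin{prop}\label{prop:conic}
A rationally connected $G$-threefold which is not $G$-solid is $G$-birational to some $Y_\alpha$. The threefold $Y_\alpha$ is rational if and only if $\alpha\in\fB$. Distinct elements of $\fB$ give threefolds that are not $G$-birational.
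\end{prop}
\begin{proof}
Combine Lemmas~\ref{lemm:nonsolid}, \ref{lemm:Yrat} and~\ref{lemm:Ydistinct}.
\end{proof}

\subsection{The Valentiner plane}

By \cite{DI}, every rational surface with a faithful $G$-action is $G$-birational to $\bP^2$, and $\bP^2$ is the only del Pezzo surface with such an action. The ring of invariants of $3.G$ on $\bC^3$ is generated in degrees $6,12,30,45$, and $\Am(\bP^2)=\bZ/3$.

\begin{lemm}\label{lemm:plane}
Every $G$-orbit in $\bP^2$ has at least $36$ points, and $G$ is its own normalizer in $\Cr_2(\bC)$. If $\Delta\subset\bP^2$ is a reduced $G$-invariant curve of degree $\delta$, then the pair $(\bP^2,\frac3\delta\Delta)$ is canonical. If $\delta<12$, then $\Delta$ is a smooth sextic.
\end{lemm}
\begin{proof}
No subgroup of index less than 36 has a faithful 2-dimensional representation. This bounds the orbits. By the Noether--Fano inequality, a birational map normalizing $G$ is therefore biregular. The normalizer of $G$ in $\PGL_3$ is finite, and $G$ is a maximal finite subgroup.

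The degrees of the invariants show that $\delta=6$ or $\delta\ge12$. If $\Delta$ has a point of multiplicity $m$, then intersecting with a general polar gives $36m(m-1)\le\delta(\delta-1)$. Hence $m\le\delta/3$, so the pair is canonical. For $\delta=6$ we get $m=1$.
\end{proof}

\begin{lemm}\label{lemm:nonsolid}
A rationally connected $G$-Mori fibre space $X\to B$ with $\dim X=3$ and $\dim B>0$ is $G$-birational to some $Y_\alpha$. Every $\fS_6$-action on a rationally connected threefold is $\fS_6$-solid.
\end{lemm}
\begin{proof}
If $\dim B=1$, then $X\simeq\bP^2\times\bP^1$ by Prokhorov's theorem \cite[Appendix B]{CS14}. If $\dim B=2$, then $G$ acts faithfully on $B$, since it cannot act faithfully on a conic. So we may identify $\bC(B)$ with $\bK$. The generic fibre is a conic over $\bK$ with a semilinear $G$-action, and it descends to $k$.

Now let $X\to B$ be an $\fS_6$-Mori fibre space. If $\dim B=2$, then $\fS_6$ acts faithfully on $B$, contrary to Lemma~\ref{lemm:plane}. If $\dim B=1$, then $G$ acts trivially on $B$, and the general fibres are mutually $G$-isomorphic planes. An odd permutation maps one of them to another. This gives an element of $\PGL_3\setminus G$ normalizing $G$, which is again impossible.
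\end{proof}

\subsection{Residues}

Taking divisors of functions and using Shapiro's lemma, we get a map
$$
\partial=(\partial_D)\colon H^2(G,\bK^\times)\to H^2(G,\mathrm{Div}\,\bP^2)=\bigoplus_D\mathrm{Hom}(G_D,\bQ/\bZ),
$$
where $D$ runs over representatives of the $G$-orbits of irreducible curves; compare \cite{KT}. Let $\alpha_0\in\fB$ be the image of the element of order 2 in $H^2(G,\bC^\times)$.

Let $\Gamma$ be $G$ or the trivial group. A \emph{$\Gamma$-model} of $Y_\alpha$ is a $\Gamma$-Mori conic bundle $Z\to B$, with a birational $\Gamma$-morphism $B\to\bP^2$, such that $Z$ is $\Gamma$-equivariantly birational to $Y_\alpha$ over $\bP^2$. We say that $Y_\alpha$ is \emph{$\Gamma$-degenerate} along a plane curve if its strict transform lies in the discriminant of every $\Gamma$-model.

\begin{lemm}\label{lemm:res}
The map $\partial\colon\fB\to\bigoplus_D\mathrm{Hom}(G_D,\bZ/2)$ has kernel $\{0,\alpha_0\}\simeq\bZ/2$ and finite cokernel. If $\alpha\in\fB$ and $\partial_D\alpha\ne0$, then $Y_\alpha$ is $G$-degenerate along the orbit of $D$, and this orbit has degree at least $12$.
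\end{lemm}
\begin{proof}
Since $H^1(G,\bZ)=H^2(G,\bZ)=0$, we have $H^2(G,\bK^\times/\bC^\times)=H^2(G,\mathrm{Div}\,\bP^2)$. So there is an exact sequence
$$
0\to H^2(G,\bC^\times)/\Am(\bP^2)\to H^2(G,\bK^\times)\xrightarrow{\ \partial\ }H^2(G,\mathrm{Div}\,\bP^2)\to H^3(G,\bC^\times).
$$
The first group is $\bZ/2$ and the last is finite. This proves the first assertion.

Let $R$ be the semilocal ring of the orbit of $D$. Suppose that some $G$-model is smooth over $R$. Its generic fibre has a $\bK$-point, so its restriction to $R$ is $\bP^1_R$. The $G$-action defines a cocycle in $\PGL_2(R)$, whose coboundary in $H^2(G,R^\times)$ maps to $\alpha$. Hence $\partial_D\alpha=0$. Finally, $\partial_D\alpha\ne0$ implies $G_D\ne G$, so the orbit of $D$ is reducible and Lemma~\ref{lemm:plane} applies.
\end{proof}

\begin{exam}\label{exam:moduli}
Choose coordinates in which an involution $\sigma\in G$ is $(x:y:z)\mapsto(-x:y:z)$. The $\sigma$-invariant function $(y-sz)/(y-tz)$ defines a class in $H^2(\langle\sigma\rangle,\bK^\times)$. Let $\alpha_{s,t}\in\fB$ be its corestriction. For general $s,t$, the lines $y=sz$ and $y=tz$ have stabilizer $\langle\sigma\rangle$, and $\partial\alpha_{s,t}$ is supported exactly on their two orbits. Thus $\alpha_{s,t}$ determines $(s,t)$ up to finitely many choices.
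\end{exam}

\subsection{Uniqueness of the fibration}

The next lemma is Sarkisov's argument \cite{Sar}. Lemma~\ref{lemm:plane} supplies its hypothesis on every model.

\begin{lemm}\label{lemm:Sark}
Let $\Gamma$ be $G$ or the trivial group. Suppose that $Y_\alpha$ is $\Gamma$-degenerate along a reduced $G$-invariant curve $\Delta$ of degree $\delta\ge12$. Then every dominant $\Gamma$-equivariant map $\pi'\colon Y_\alpha\dashrightarrow B'$ with uniruled general fibres factors through $\pi\colon Y_\alpha\dashrightarrow\bP^2$.
\end{lemm}
\begin{proof}
Choose a smooth projective $\Gamma$-threefold $Y$, birational to $Y_\alpha$, on which $\pi$ and $\pi'$ are morphisms. Let $\cM$ be the pullback of an invariant very ample linear system on $B'$. Suppose that $\pi'$ does not factor through $\pi$. Then $K_Y+\mu\cM$ is trivial on the generic fibre of $\pi$ for some rational $\mu>0$.

Run the equivariant MMP for the terminal pair $(Y,\mu\cM)$ over $\bP^2$. By abundance, it ends with a fibration over a surface $B_1$, birational over $\bP^2$, from which the adjoint divisor is pulled back. Then run the equivariant MMP for the canonical class over $B_1$. Its steps are crepant for the pair. We obtain a $\Gamma$-model $p\colon Z\to B$ such that $(Z,\mu\cM_Z)$ is canonical and
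$$
K_Z+\mu\cM_Z\sim_\bQ p^*A
$$
for a $\bQ$-divisor $A$ on $B$.

Let $\Delta_Z$ be the discriminant. Outside a finite subset of $B$, the map $p$ is a flat conic bundle with smooth total space, so $p_*(K_Z^2)\sim_\bQ-4K_B-\Delta_Z$ \cite{Sar}. For general $M_1,M_2\in\cM_Z$, this gives
$$
4A\sim_\bQ 4K_B+\Delta_Z+\mu^2p_*(M_1\cdot M_2).
$$
Let $\widetilde\Delta\le\Delta_Z$ be the strict transform of $\Delta$. By Lemma~\ref{lemm:plane}, the class $K_B+\frac3\delta\widetilde\Delta$ is $\bQ$-effective. Since $\frac3\delta\le\frac14$, so is $A$. As $(Z,\mu\cM_Z)$ is canonical, $K_Y+\mu\cM$ is $\bQ$-effective too. But it is negative on a covering family of rational curves in the fibres of $\pi'$, a contradiction.
\end{proof}

\begin{lemm}\label{lemm:Yrat}
The threefold $Y_\alpha$ is rational if and only if $\alpha\in\fB$.
\end{lemm}
\begin{proof}
If $\alpha\in\fB$, then $C_\alpha$ splits over $\bK$, and $Y_\alpha$ is rational. Otherwise $\alpha_\bK\in\Br(\bK)$ is ramified along a nonempty $G$-invariant curve $\Delta$, and $Y_\alpha$ is degenerate along $\Delta$ for the trivial group. If $\deg\Delta\ge12$, then $Y_\alpha$ is irrational by Lemma~\ref{lemm:Sark}, since the linear projections of $\bP^3$ do not all factor through one map to a surface. If $\Delta$ is a smooth sextic, then $Y_\alpha$ is birational to a standard conic bundle over $\bP^2$ with discriminant $\Delta$ \cite{Sar}. Such a conic bundle is irrational when $\deg\Delta\ge6$ \cite[Th\'eor\`eme 4.9]{Bea77}.
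\end{proof}

\begin{lemm}\label{lemm:Ydistinct}
If $\alpha,\beta\in\fB$ and $Y_\alpha$ is $G$-birational to $Y_\beta$, then $\alpha=\beta$.
\end{lemm}
\begin{proof}
Suppose that $\partial\alpha\ne0$. By Lemmas~\ref{lemm:res} and~\ref{lemm:Sark}, the birational map covers a birational self-map of $\bP^2$ normalizing $G$. By Lemma~\ref{lemm:plane}, we may compose with an element of $G$ and assume that this self-map is the identity. We then have a $G$-equivariant isomorphism of the generic fibres over $\bK$, so $C_\alpha\simeq C_\beta$.

By symmetry, only the case $\alpha,\beta\in\{0,\alpha_0\}$ remains. We have $\Am(Y_0)=\bZ/3$. On the other hand, $\Am(Y_{\alpha_0})=\bZ/6$, because $\alpha_0$ vanishes in $\Br(k(C_{\alpha_0}))$.
\end{proof}

\section{$\fA_6$-actions on non-Gorenstein Fano threefolds}\label{sect:nonGor}

In this section, $\Gamma$ is $G$ or $\fS_6$, and $X$ is a $\Gamma$-solid $\Gamma$-Fano threefold. Put $L=-K_X$ and $d=L^3$. Our goal is the following.

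\begin{prop}\label{prop:Gor}
The threefold $X$ is Gorenstein.
\end{prop}
\begin{proof}
Otherwise we are in one of the three cases of Lemma~\ref{lemm:basket}. They are excluded by Lemmas~\ref{lemm:N6}, \ref{lemm:N12} and~\ref{lemm:N15}.
\end{proof}

For the rest of the section, we assume that $X$ is not Gorenstein.

\subsection{Non-Gorenstein points}

We first bound the degree, in the spirit of \cite{Kaw92}.

\begin{lemm}\label{lemm:stable}
One has $d<3L\cdot c_2(X)$.
\end{lemm}
\begin{proof}
By Theorem~\ref{theo:Bog}, it suffices to show that $T_X$ is semistable. Suppose not. The maximal destabilizing subsheaf is $\Gamma$-invariant, of rank 1 or 2, and has positive slope. By the theorem of Bogomolov and McQuillan, it is a foliation whose general leaves are algebraic with rationally connected closures; see \cite{KST}. The map to the space of leaves is $\Gamma$-equivariant. A relative MMP then produces a $\Gamma$-Mori fibre space with a base of positive dimension, contradicting solidity.
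\end{proof}

\begin{lemm}\label{lemm:basket}
The basket of $X$ consists of $N$ points of index $2$, and one of the following holds:
\begin{itemize}
\item $N=6$, $d<45$, and $X$ has six points $\frac12(1,1,1)$, with stabilizers $\fA_5$ in $G$;
\item $N=12$ and $d<18$;
\item $N=15$, $d<\frac92$, and $X$ has fifteen points $\frac12(1,1,1)$, with stabilizers $\fS_4$ in $G$.
\end{itemize}
If $P$ is a non-Gorenstein point, then $[G_P,G_P]$ is $\fA_5$ or $\fA_4$, and each of its involutions fixes pointwise a surface through $P$.
\end{lemm}
\begin{proof}
Lemma~\ref{lemm:stable} and Theorem~\ref{theo:RR} give $\sum(r_i-1/r_i)<24$. Let $P$ be a point of index $r>1$, and let $H=G_P$. The orbit of $P$ has length 6, 10 or 15. In the last two cases, $P$ must be of type $\frac12(1,1,1)$.

An extension $\widetilde H$ of $H$ by $\mu_r$ acts on the index-one cover of $(X,P)$. It acts faithfully on the tangent space $T$ of this cover, where $\dim T\le4$. The fibre of the canonical sheaf of the cover is a character of $\widetilde H$ which is faithful on $\mu_r$. Hence $\mu_r$ is central, and $[\widetilde H,\widetilde H]$ maps isomorphically onto $[H,H]$.

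If $H=\fF_{36}$, then $\dim T=3$. But $\widetilde H$ permutes the nonzero weights of $[H,H]=C_3^2$ in orbits of length 4, which is impossible. If $H=\fA_5$, then some $\mu_r$-eigenspace of $T$ has dimension at least 3. By the classification of terminal singularities, this forces $r=2$. So $N\in\{6,12,15\}$, and the bounds on $d$ follow from Lemma~\ref{lemm:stable}.

For $r=2$, the classification gives eigenspaces $T=T^-\oplus T^+$ with $\dim T^-=3$ and $\dim T^+\le1$. An involution of $[\widetilde H,\widetilde H]$ is trivial on $T^+$ and has eigenvalues $1,-1,-1$ on $T^-$. Its product with the generator of $\mu_2$ is a reflection, so it fixes a surface in the cover.
\end{proof}

\subsection{Surfaces fixed by involutions}

For an involution $\sigma\in G$, let $F_\sigma\ne0$ be the divisorial part of its fixed locus. Distinct $F_\sigma$ have no common component, because the pointwise stabilizer of a surface is cyclic. If $F_\sigma$ passes through a point $P$ of type $\frac12(1,1,1)$, then its preimage in $\bC^3$ is a plane. Therefore two such surfaces through $P$ share a curve, and a sum of $j$ of them is Cartier at $P$ if and only if $j$ is even.

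The divisor $2L$ is Cartier, and a general member of $|2mL|$ avoids the singular points for $m\gg0$. Restricting to such surfaces defines $L\cdot D\cdot D'\in\frac12\bZ$ for any Weil divisors $D,D'$. Put $f=L^2\cdot F_\sigma$. The divisor $\sum_\sigma F_\sigma$ is $\Gamma$-invariant, so it is numerically equivalent to $aL$ for some $a>0$. Write $L\equiv qA$, where $A$ is the ample generator of $\Cl(X)^\Gamma$ modulo torsion. Since $2A$ is Cartier, $2A^3$ is an integer. Hence
\begin{equation}\label{eq:div}
45f=ad,\qquad 2f\in\bZ,\qquad qa\in\bZ,\qquad q^3\mid 2d.
\end{equation}

\begin{lemm}\label{lemm:upper}
A section $s\in H^0(mL)$ with $\sigma s=(-1)^{m+1}s$ vanishes on $F_\sigma$. If $m$ is odd and $H^0(mL)$ contains an irreducible representation of dimension $1,5,9,8$ or $10$, then $a/m$ is at most $1,3,5,9$ or $15$, respectively.
\end{lemm}
\begin{proof}
At a general point of $F_\sigma$, the involution $\sigma$ acts on the fibre of $mL$ by $(-1)^m$. This proves the first assertion. For odd $m$, the vector of Lemma~\ref{lemm:vectors} therefore vanishes on $e$ of the surfaces $F_\sigma$. Thus $ef\le md$, that is, $a\le45m/e$.
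\end{proof}

\begin{lemm}\label{lemm:lower}
Let $n$ be the number of involutions $\tau\ne\sigma$ such that $F_\sigma\cap F_\tau$ contains a curve. Then $f(a+3)\ge n/2$.
\end{lemm}
\begin{proof}
Every curve has $L$-degree at least $\frac12$, so
$$
af=\sum_\tau L\cdot F_\sigma\cdot F_\tau\ge L\cdot F_\sigma^2+\frac n2.
$$
It suffices to prove that $L\cdot D^2\ge-3L^2\cdot D$ for each component $D$ of $F_\sigma$. The surface $D$ is smooth wherever $X$ is. Let $S$ be a resolution of $D$, and let $M$ be the pullback of $2L$ to $S$. Then $M$ is nef and big, and $M^2=4L^2\cdot D\ge2$. By adjunction, the required inequality is $K_S\cdot M\ge-2M^2$.

If it fails, then $h^0(K_S+jM)=0$ for $j=0,1,2$. By Kawamata--Viehweg vanishing, the polynomial $\chi(K_S+jM)$ vanishes at $j=1,2$. So it equals $\frac12M^2(j-1)(j-2)$, and $\chi(\cO_S)=M^2\ge2$. This contradicts $h^0(K_S)=0$.
\end{proof}

\subsection{The three baskets}

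Put $V=H^0(L)$. Then $\dim V=\frac d2+3-\frac N4$.

\begin{lemm}\label{lemm:N6}
One has $N\ne6$.
\end{lemm}
\begin{proof}
Suppose that $N=6$. An involution $\sigma$ fixes two of the six points. Their stabilizers contain 15 involutions each, and have three involutions in common. Hence $n\ge26$, and
\begin{equation}\label{eq:13}
f(a+3)\ge13.
\end{equation}
We have $d=2\dim V-3$, so $d$ is an odd integer, $d\le43$, and $V\ne0$. Lemma~\ref{lemm:upper} gives $a\le15$. Also, $V$ does not contain $\rp1$: otherwise $a\le1$ and $f<1$, against \eqref{eq:13}.

By \eqref{eq:div}, either $d=27$ and $3a\in\bZ$, or $a\in\bZ$ and $45\mid ad$. In both cases $d$ is divisible by 3 or 5. Since $\dim V$ is a sum of numbers from $\{5,8,9,10\}$, only the following possibilities remain. The third row comes from Lemma~\ref{lemm:upper} and the fourth from \eqref{eq:div}.
$$
\begin{array}{c|cccccc}
d&15&25&27&33&35&39\\
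\dim V&9&14&15&18&19&21\\\hline
a\text{ is at most}&5&3&3&9&5&3\\
a\text{ is a multiple of}&3&9&5/3&15&9&15
\end{array}
$$
Thus $(d,a)$ is $(15,3)$ or $(27,\frac53)$. In both cases $f=1$, and \eqref{eq:13} fails.
\end{proof}

\begin{lemm}\label{lemm:N12}
One has $N\ne12$.
\end{lemm}
\begin{proof}
Suppose that $N=12$. Then $d=2\dim V<18$. Since $a=45f/d>1$, the space $V$ does not contain $\rp1$, so $\dim V$ is 5 or 8. If $d=10$, then $a\le3$, while \eqref{eq:div} gives $9\mid a$. If $d=16$, then $a\le9$, while \eqref{eq:div} gives $45\mid2a$.
\end{proof}

\begin{lemm}\label{lemm:N15}
One has $N\ne15$.
\end{lemm}
\begin{proof}
Suppose that $N=15$. Then $d=2\dim V+\frac32<\frac92$, so $\dim V\le1$. Since $a=45f/d>1$, we get $V=0$. Hence $d=\frac32$ and $a=30f\ge15$. Theorem~\ref{theo:RR} gives
$$
h^0(2L)=5,\qquad h^0(3L)=10,\qquad h^0(5L)=41.
$$
By Lemma~\ref{lemm:upper}, $H^0(3L)$ has no summand of dimension 1 or 5, so it is $\rp{10}$. If $G$ acted trivially on $H^0(2L)$, multiplication would embed five copies of $\rp{10}$ in $H^0(5L)$, which is too small. So, up to an automorphism of $G$, we have $H^0(2L)=\rp5$.

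Let $s_{ij}=x_i-x_j\in H^0(2L)$. By Lemma~\ref{lemm:upper}, this section vanishes on the six surfaces $F_{(ij)(kl)}$. Thus $6f\le2d=3$, which forces
$$
f=\tfrac12,\qquad a=15,\qquad \mathrm{div}(s_{ij})=\sum_{\{k,l\}}F_{(ij)(kl)}.
$$
Since $2L$ is Cartier, each non-Gorenstein point $P$ lies on an even number of these six surfaces. There are two conjugacy classes of $\fS_4$ in $G$.

Suppose that $G_P$ is the stabilizer of the partition $12|34|56$. It contains only one involution of the form $(13)(kl)$. By parity, $s_{13}(P)\ne0$. So evaluation at $P$ is a one-dimensional $G_P$-equivariant quotient of $\rp5$. But the restriction of $\rp5$ to $G_P$ is a sum of irreducible representations of dimensions 2 and 3.

We may therefore assume that $G_P$ is the stabilizer of $\{5,6\}$. Its involutions of the form $(12)(kl)$ are $(12)(34)$ and $(12)(56)$. The first lies in $[G_P,G_P]$, so $P\in F_{(12)(34)}$. By parity, $P\in F_{(12)(56)}$. Conjugating, we see that $P\in F_\tau$ for all nine involutions $\tau\in G_P$.

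Now $\sigma=(12)(34)$ lies in the stabilizers of $\{1,2\}$, $\{3,4\}$ and $\{5,6\}$. Any two of these share exactly the involutions $(12)(34)$, $(12)(56)$ and $(34)(56)$, so together they contain 21 involutions. Hence $n\ge20$. Since $f(a+3)=9$, this contradicts Lemma~\ref{lemm:lower}.
\end{proof}

\section{$\fA_6$-actions on Gorenstein Fano threefolds}\label{sect:Gor}

This section proves the following result, which needs no assumption on $\Cl(X)$.

\begin{prop}\label{prop:list}
Let $X$ be a terminal Gorenstein Fano threefold with $\rho(X)=1$ and a $G$-action. Up to an automorphism of $G$, it is $G$-isomorphic to $\bP^3$ or to a threefold in \eqref{eq:list}.
\end{prop}
\begin{proof}
Combine Lemmas~\ref{lemm:index}, \ref{lemm:small} and~\ref{lemm:large}.
\end{proof}

When $X$ has Fano index one, we write $(-K_X)^3=2g-2$ and $V=H^0(-K_X)$, so that $\dim V=g+2$. By Theorem~\ref{theo:Nam} and the smooth classification \cite{IP}, either $2\le g\le10$ or $g=12$.

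\subsection{Higher index and small genus}

\begin{lemm}\label{lemm:index}
If $X$ has Fano index at least $2$, then $X$ is $\bP^3$, $X_2$ or $X_3$.
\end{lemm}
\begin{proof}
The threefold $X$ is $\bP^3$, a quadric, or a del Pezzo threefold of degree at most 5; see \cite{Shin} and \cite[Part I]{Pro13}. The only $G$-invariant quadric and cubic in $\bP^4$ are $X_2$ and $X_3$. We exclude the other degrees.

In degree 1, the unique base point of $|-\frac12K_X|$ would be fixed by $G$. In degree 2, the branch divisor would be an invariant quartic in $\bP^3$. In degree 4, the two quadrics defining $X\subset\bP^5$ span a trivial representation of $6.G$. So the ambient 6-dimensional representation factors through $2.G$, with the centre acting by scalars, and we may assume that it is $\rp1\oplus\rp5$. The invariant quadrics $x_0^2$ and $p_2$ then define a non-reduced scheme. In degree 5, Theorem~\ref{theo:Nam} and Corollary~\ref{coro:smooth} below give an action of $\fF_{18}$ on the smooth quintic del Pezzo threefold. Its automorphism group $\PGL_2$ does not contain $C_3^2$.
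\end{proof}

\begin{lemm}\label{lemm:small}
If $X$ has Fano index one, then $G$ acts nontrivially on $V$. If moreover $g\le5$, then $X$ is $X_4(t)$, $X_4(\infty)$ or $X_6(u,v)$.
\end{lemm}
\begin{proof}
We begin as in \cite[Section 2]{Fue}. A nonempty base locus of $|-K_X|$ is a point or a smooth rational curve \cite{Shin}, and would contain a $G$-fixed point. So $|-K_X|$ is free. It defines either a projectively normal embedding or a double cover of a variety $W$ of minimal degree \cite{PCS}. In particular $V$ is nontrivial, and $g\ge3$.

Suppose that we have a double cover with $g\ge4$. Then $W$ is a smooth scroll, or a cone whose vertex is a point or a line. The first contradicts $\rho(X)=1$, and the second gives a $G$-fixed point on $X$.

For $g\le5$ we may assume that $V=\rp5\oplus\rp1^{g-3}$. If $g=3$, then $X$ is an invariant quartic or a double cover of $X_2$ branched along an invariant quartic section. This gives $X_4(t)$ and $X_4(\infty)$; the value $t=\frac14$ is the Igusa quartic, which is not terminal. If $g=4$, then $X$ is cut out by an invariant quadric and an invariant cubic. As $X$ is integral and terminal, it is $X_6(u,v)$.

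If $g=5$, the quadrics through $X$ form a 3-dimensional, hence trivial, representation. The invariant quadrics are spanned by $p_2$ and the quadrics in the two invariant coordinates. So $X$ lies on a quadric of rank at most 2, which is absurd.
\end{proof}

\subsection{Equivariant smoothings}

The next lemma is an equivariant form of the smoothing argument of \cite{NS,Nam,FL}.

\begin{lemm}\label{lemm:smooth}
Let a finite group $H$ act on a terminal Gorenstein Fano threefold $X$. Suppose that each singular germ $(X,P)$ is defined, in its tangent space, by an $H_P$-invariant equation. Then $X$ has an $H$-equivariant smoothing.
\end{lemm}
\begin{proof}
Let $T^1_P$ be the module of first-order deformations of $(X,P)$. It is cyclic, and $H_P$ acts trivially on the line $T^1_P/\mathfrak m_PT^1_P$ by assumption. We claim that
\begin{equation}\label{eq:surj}
\Ext^1(\Omega_X,\cO_X)\to\bigoplus_PT^1_P/\mathfrak m_PT^1_P
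\end{equation}
is surjective.

Let $U$ be the smooth locus of $X$. Let $\nu\colon Y\to X$ be a log resolution which is an isomorphism over $U$, with exceptional divisor $E=\bigsqcup E_P$. Put $\cF=\Omega^2_Y(\log E)(-E)\otimes\nu^*\omega_X^{-1}$. Then $\cF|_U=T_U$, so $\Ext^1(\Omega_X,\cO_X)=H^1(U,\cF)$. Steenbrink's vanishing theorem \cite[Theorem 2]{Ste} gives $H^2(Y,\cF)=0$. So the coboundary map
$$
H^1(U,\cF)\to\bigoplus_PT^1_P\to\bigoplus_PH^2_{E_P}(Y,\cF)
$$
is surjective. The second arrow is $\cO_X$-linear.

The group $H^2_{E_P}(Y,\cF)$ is dual to $(R^1\nu_*\Omega^1_Y(\log E))_P$. At a node, the latter has dimension one. At any other singular point it contains $(R^1\nu_*\Omega^1_Y(\log E)(-E))_P$, since the link has $b_1=0$, and this subspace is nonzero by \cite[Section 2]{NS}. Thus $H^2_{E_P}(Y,\cF)$ is a nonzero quotient of the cyclic module $T^1_P$. It therefore surjects onto $T^1_P/\mathfrak m_PT^1_P$, which proves the claim.

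Taking invariants in \eqref{eq:surj}, we find an $H$-invariant first-order deformation whose components are all nonzero. Since $\Ext^2(\Omega_X,\cO_X)=0$ and $H$ is linearly reductive, it extends to an $H$-equivariant formal deformation. This is algebraizable because $-K_X$ is ample. The total space is regular, so the generic fibre is smooth.
\end{proof}

\begin{coro}\label{coro:smooth}
Let $X$ be a terminal Gorenstein Fano threefold with a $G$-action and at most $29$ singular points. Then $X$ has an $H$-equivariant smoothing for every subgroup $H\subset G$ isomorphic to $\fA_5$ or $\fF_{18}$.
\end{coro}
\begin{proof}
The stabilizer $G_P$ of a singular point is $\fA_5$, $\fF_{36}$, $\fS_4$ or $\fF_{18}$. It acts faithfully on the 4-dimensional tangent space $T$. The local equation is semi-invariant with nonzero quadratic part, so its character occurs in $\Sym^2T^\vee$.

The group $\fA_5$ has no nontrivial characters. For $\fS_4$, the space $T$ has irreducible summands of dimensions 3 and 1. For $\fF_{18}$, it has two non-isomorphic summands of dimension 2. In both cases, $\Sym^2T^\vee$ does not contain the sign character. For $\fF_{36}$, it follows that the equation is invariant under $\fF_{18}$. This subgroup contains $H_P$, since $H$ has no element of order 4. So Lemma~\ref{lemm:smooth} applies.
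\end{proof}

\subsection{Large genus}

\begin{lemm}\label{lemm:large}
If $X$ has Fano index one, then $g\le5$.
\end{lemm}
\begin{proof}
Suppose that $g\ge6$. A smoothing has $h^{1,2}\le10$, so Theorem~\ref{theo:Nam} and Corollary~\ref{coro:smooth} apply. Let $X'$ be an $H$-equivariant smoothing, with $H$ chosen below. Then $H$ acts faithfully on $X'$, and $H^0(-K_{X'})\simeq V|_H$.

\smallskip
\emph{Genus $6$.} Since $V$ is nontrivial of dimension 8, we can choose $H\simeq\fA_5$ so that $V|_H$ contains the irreducible representation of dimension 5. The threefold $X'$ has a canonical map to $\mathrm{Gr}(2,U)$, with $\dim U=5$, and the cokernel of $\wedge^2U^\vee\to H^0(-K_{X'})$ has dimension at most one \cite{DK}. As $\dim U$ is odd, $H$ acts linearly on $U$. But the exterior square of a 5-dimensional representation of $\fA_5$ has only irreducible summands of dimensions 1, 3 and 4.

\smallskip
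\emph{Genus $7$, $9$, $10$.} Take $H\simeq\fA_5$. We use \cite[Theorem 1.1.1, Lemma 4.3.4, Corollary 4.3.5]{KPS}. For $g=7$, the group $\Aut(X')$ acts faithfully on a smooth curve of genus 7. For $g=9$, it acts faithfully on the projectivization of a simple rank two bundle over a curve of genus 3. For $g=10$, it acts faithfully on an abelian surface.

By Riemann--Hurwitz, $\fA_5$ acts faithfully on no curve of genus 3 or 7. The fibrewise automorphisms of the ruled surface form a 2-group. Finally, $\fA_5$ cannot act faithfully on an abelian surface, since it has no faithful 2-dimensional representation.

\smallskip
\emph{Genus $8$.} Take $H\simeq\fF_{18}$. Then $X'$ is cut out in $\mathrm{Gr}(2,U)$, with $\dim U=6$, by a canonical 5-dimensional space $A\subset\wedge^2U^\vee$. The Pfaffian cubic in $\bP(A)$ is smooth, and $\Aut(X')$ acts faithfully on it \cite[Corollary 4.3.5, Section B.6]{KPS}. The obstruction to lifting the action of $H$ to $U$ is killed by $\dim U=6$ and by $2\dim A=10$. It vanishes, since $H^2(H,\bC^\times)$ has odd order.

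The $C_3^2$-weights of $A$ must be $0,\pm\chi_1,\pm\chi_2$, with $\chi_1,\chi_2$ independent. The Pfaffian is invariant under $C_3^2=[H,H]$. Let $\omega_i\in A$ be a nonzero vector of weight $\chi_i$. The differential of the Pfaffian at $\omega_i$ vanishes on all weight vectors other than $\omega_i$. By smoothness, $\mathrm{Pf}(\omega_i)\ne0$. So the multiset of weights of $U^\vee$ is stable under $\chi\mapsto\chi_i-\chi$, and also under $\chi\mapsto-\chi$. It is then stable under all translations, and $9$ divides $\dim U$. This is absurd.

\smallskip
\emph{Genus $12$.} Take $H\simeq\fF_{18}$. By \cite{Muk92,Sch}, $X'$ is the variety of polar hexagons of a canonically associated plane quartic, and $\Aut(X')$ acts faithfully on that plane. The obstruction to lifting this action to $\bC^3$ is killed by 3 and by 4. But $H$ has no faithful 3-dimensional representation.
\end{proof}

\section{Rationality of the Fano models}\label{sect:irr}

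\begin{prop}\label{prop:rat}
The rational threefolds in \eqref{eq:list} are $X_2$, $X_3$, and $X_4(t)$ for $t\in\{\frac12,\frac16,\frac7{10}\}$.
\end{prop}
\begin{proof}
These threefolds are rational; see \cite{CS16,CKS}. The other quartics are irrational by \cite{Bea13}, and $X_4(\infty)$ is irrational by \cite{PS}. The remaining case is Lemma~\ref{lemm:sextic}.
\end{proof}

We use the action on the intermediate Jacobian, following Beauville's method \cite{Bea13}.

\begin{lemm}\label{lemm:CG}
Let $Y$ be a smooth projective rationally connected $G$-threefold. Suppose that $R=H^{2,1}(Y)$ embeds in $\rp1\oplus\rp5\oplus\rp5\oplus\rp9$, and contains more copies of $\rp5$ than of $\rp1$. Then $Y$ is irrational.
\end{lemm}
\begin{proof}
If $Y$ is rational, its intermediate Jacobian is a product of Jacobians of curves \cite{CG}. The group $G$ permutes the factors, and their orbits split $R$ into summands. Let $R'$ be a summand containing $\rp5$. It suffices to show that $R'$ is $\rp1\oplus\rp5$ or $\rp1\oplus\rp5\oplus\rp9$.

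Suppose that the orbit is a single Jacobian. Since $G$ is perfect, Torelli's theorem shows that the action comes from the curve. A 3-cycle has traces $1,2,0$ on $\rp1,\rp5,\rp9$, so its trace on $R'$ is at least 2. The Lefschetz formula then gives a negative number of fixed points.

So $R'$ is induced from a maximal subgroup, and its dimension is divisible by 6, 10 or 15. Apart from the two desired cases, this leaves $\rp5\oplus\rp5$ and $\rp1\oplus\rp5\oplus\rp5\oplus\rp9$. These would be induced from a representation of $\fF_{36}$ of dimension at most 2, which is a sum of characters. But the characters of $\fF_{36}$ induce $\rp1\oplus\rp9$, $\rp5\oplus\rp5'$ and $\rp{10}$.
\end{proof}

\begin{lemm}\label{lemm:sextic}
Every $X=X_6(u,v)$ is irrational.
\end{lemm}
\begin{proof}
Suppose first that $X$ is smooth. With $V=\rp1\oplus\rp5$, the Jacobian ring presents $H^{2,1}(X)$ as a quotient of $V\oplus\Sym^2V$ by $V\oplus\rp1$. Thus
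$$
H^{2,1}(X)=\rp1\oplus\rp5\oplus\rp5\oplus\rp9,
$$
and Lemma~\ref{lemm:CG} applies.

At a singular point, $x_1,\dots,x_6$ take at most two values, by the Vandermonde determinant. It follows that the K3 surface $S=X\cap\{x_0=0\}$ is smooth. At a singular point of $X$, the vector $(x_1,\dots,x_6)$ is proportional to a permutation of
$$
(5,-1,-1,-1,-1,-1),\quad(2,2,-1,-1,-1,-1),\quad\text{or}\quad(1,1,1,-1,-1,-1).
$$
These occur for $v^2/u^3=\frac8{15},\frac1{12},0$ respectively. So the singular locus is one orbit, of length 6, 15 or 20. The tangent space consists of the vectors with sum zero on each of the two blocks of coordinates. The tangent cone is the difference of the sums of squares on the blocks, so the point is a node. Its stabilizer acts on the tangent space with determinant one, and hence preserves the orientation of the vanishing cycle.

Let $X'$ be a nearby smooth member of the family, and let $W\subset H_3(X',\bC)$ be the span of the vanishing cycles. Then $W$ is a quotient of the permutation representation on the nodes, which is
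$$
\rp1\oplus\rp5,\qquad\rp1\oplus\rp5\oplus\rp9,\qquad\text{or}\qquad\rp1\oplus\rp5\oplus\rp5'\oplus\rp9.
$$
The kernel is $(\Cl(X)/\Pic(X))\otimes\bC$. The restriction $\Cl(X)\to\Pic(S)$ is injective: this holds for a general hyperplane section by \cite{RS}, and so for $S$ by deformation. The action of $G$ on $S$ is symplectic, and $H^2(S,\bQ)^G$ has rank 3 \cite{Muk88}. It contains the transcendental part, so $\rk\Pic(S)^G=1$. Thus $\rk\Cl(X)^G=1$, and $W$ contains $\rp1$.

Let $Y$ be the blowup of the nodes. Then $H^3(Y)\simeq W^\perp/W$. All the representations involved are self-dual, so $H^{2,1}(Y)\oplus W\simeq H^{2,1}(X')$. Therefore $H^{2,1}(Y)$ contains $\rp5$ but not $\rp1$, and Lemma~\ref{lemm:CG} applies again.
\end{proof}

\section{Proof of Theorems \ref{theo:A6}, \ref{theo:S6} and \ref{theo:RC}}\label{sect:proof}

We need the invariant class groups of two quartics. By \cite[Theorem 5.1]{CKS},
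\begin{equation}\label{eq:ranks}
\rk\Cl(X_4(\tfrac16))^G=1,\qquad\rk\Cl(X_4(\tfrac7{10}))^G=2,\qquad\rk\Cl(X_4(\tfrac7{10}))^{\fS_6}=1.
\end{equation}

\subsection{$\fA_6$-actions}

\begin{proof}[Proof of Theorem~\ref{theo:RC}]
If the threefold is not $G$-solid, apply Proposition~\ref{prop:conic}. Otherwise it is $G$-birational to a $G$-Fano threefold $X$, which is Gorenstein by Proposition~\ref{prop:Gor}. By \cite[Part II]{Pro13}, a Gorenstein $\Gamma$-Fano threefold has $\rho\le4$, for any $\Gamma$. So $G$ acts trivially on $\Pic(X)$, and $\rho(X)=1$. Now apply Proposition~\ref{prop:list}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:A6}]
The non-solid classes are given by Proposition~\ref{prop:conic}. In the solid case, the previous proof gives a $G$-Fano model which is $\bP^3$ or belongs to \eqref{eq:list}. By Proposition~\ref{prop:rat} and \eqref{eq:ranks}, it is one of
$$
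\bP^3,\quad X_2,\quad X_3,\quad X_4(\tfrac12),\quad X_4(\tfrac16).
$$
These are pairwise non-isomorphic $G$-Fano threefolds, and the first four are $G$-birationally rigid by \cite{CS14}. So no two of them are $G$-birational.

In each of the five cases, an invariant Weil divisor class is $\bQ$-Cartier, hence Cartier, hence a multiple of $\cO(1)$. Thus $\Am(\bP^3)=\bZ/2$, and the other four have trivial Amitsur group. Since $\Am(Y_\alpha)$ contains $\Am(\bP^2)=\bZ/3$, none of the five is $G$-birational to any $Y_\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
The statements about $\Am(X)$ follow from the groups just computed. Having a $C_3^2$-fixed point is a birational invariant of smooth projective varieties, by the theorem of Koll\'ar and Szab\'o \cite[Appendix]{RY}. There is no such point on $\bP^2$, hence none on $Y_\alpha$.

On $\bP^3$, the action of $C_3^2$ lifts to a linear one, so it has a fixed point. On $X_2$ and on the quartics, $(1:\zeta_3:\zeta_3^2:0:0:0)$ is a smooth fixed point. On $X_3$, the group $C_3^2$ fixes a node, and it fixes a point of the exceptional quadric over that node.
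\end{proof}

\subsection{$\fS_6$-actions}

\begin{proof}[Proof of Theorem~\ref{theo:S6}]
By Lemma~\ref{lemm:nonsolid} and Proposition~\ref{prop:Gor}, each conjugacy class is represented by a rational Gorenstein $\fS_6$-Fano threefold $X$.

Suppose that $\rho(X)>1$. By \cite[Part II, Theorem 1.2 and Section 6]{Pro13}, a smoothing of $X$ belongs to one of eight families, all with $\rho\le4$, and has the same nef cone as $X$. In each family this cone is simplicial, so $\fS_6$ permutes its rays transitively. As $G$ acts trivially on $\Pic(X)$, we get $\rho(X)=2$. Then $(-K_X)^3\in\{12,20,28,48\}$, and $X$ has at most 27 singular points by Theorem~\ref{theo:Nam}.

In degree 20, a smoothing is the blowup of $\bP^3$ along a sextic curve of genus 3. In degree 28, it is the blowup of a quadric along a twisted quartic. By Corollary~\ref{coro:smooth}, $\fA_5$ would act faithfully on the first curve, or $\fF_{18}$ on the second. Both are impossible.

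In degrees 12 and 48, an extremal nef class defines a $G$-equivariant morphism onto $\bP^2$ whose general fibre is a conic. By Lemma~\ref{lemm:plane}, all $G$-orbits on $X$ have at least 36 points, so $X$ is smooth. In degree 12, it is a standard conic bundle with discriminant of degree 6, hence irrational \cite{Bea77}. In degree 48, it is the flag variety. Then $\fS_6$ acts on $H^0(T_X)=\mathfrak{sl}_3$, which is irreducible under $G$. But $\fS_6$ has no irreducible representation of dimension 8; see also \cite{Fue}.

Thus $\rho(X)=1$. By Propositions~\ref{prop:list} and~\ref{prop:rat}, $X$ is one of the six threefolds in the statement. The $\fS_6$-action is the given one, since the normalizer of $G$ in $\PGL_4$ or $\PGL_5$ is $\fS_6$.

It remains to see that the six classes are distinct, as noted in \cite{Fue}. Five of them are distinguished by Theorem~\ref{theo:A6}. The sixth threefold $X_4(\frac7{10})$ is $G$-birational to $\bP^3$ \cite{CS16}. It is not $\fS_6$-birational to $\bP^3$, because it is an $\fS_6$-Fano threefold by \eqref{eq:ranks}, and $\bP^3$ is $\fS_6$-birationally rigid \cite{CS19}.
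\end{proof}

\begin{thebibliography}{99}
\bibitem{Bea77} A. Beauville, Vari\'et\'es de Prym et jacobiennes interm\'ediaires, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 10 (1977).
\bibitem{Bea13} A. Beauville, Non-rationality of the $\fS_6$-symmetric quartic threefolds, arXiv:1212.5345.
\bibitem{BCDP} J. Blanc, I. Cheltsov, A. Duncan, Yu. Prokhorov, Finite quasisimple groups acting on rationally connected threefolds, \emph{Math. Proc. Cambridge Philos. Soc.} 174 (2023).
\bibitem{CKS} I. Cheltsov, A. Kuznetsov, C. Shramov, Coble fourfold, $\fS_6$-invariant quartic threefolds, and Wiman--Edge sextics, \emph{Algebra Number Theory} 14 (2020).
\bibitem{CS14} I. Cheltsov, C. Shramov, Five embeddings of one simple group, \emph{Trans. Amer. Math. Soc.} 366 (2014).
\bibitem{CS16} I. Cheltsov, C. Shramov, Two rational nodal quartic 3-folds, \emph{Q. J. Math.} 67 (2016).
\bibitem{CS19} I. Cheltsov, C. Shramov, Finite collineation groups and birational rigidity, \emph{Selecta Math.} 25 (2019).
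\bibitem{CG} C. H. Clemens, P. Griffiths, The intermediate Jacobian of the cubic threefold, \emph{Ann. of Math.} 95 (1972).
\bibitem{Atlas} J. Conway, R. Curtis, S. Norton, R. Parker, R. Wilson, \emph{Atlas of finite groups}, Oxford Univ. Press, 1985.
\bibitem{DK} O. Debarre, A. Kuznetsov, Gushel--Mukai varieties: classification and birationalities, \emph{Algebr. Geom.} 5 (2018).
\bibitem{dJ} A. J. de Jong, The period-index problem for the Brauer group of an algebraic surface, \emph{Duke Math. J.} 123 (2004).
\bibitem{DI} I. Dolgachev, V. Iskovskikh, Finite subgroups of the plane Cremona group, \emph{Progr. Math.} 269 (2009).
\bibitem{FL} R. Friedman, R. Laza, Deformations of singular Fano and Calabi--Yau varieties, arXiv:2203.04823.
\bibitem{Fue} S. Fuentes, Almost simple subgroups of the space Cremona group, arXiv:2610.31628.
\bibitem{GKP} D. Greb, S. Kebekus, T. Peternell, Projectively flat klt varieties, \emph{J. \'Ec. polytech. Math.} 8 (2021).
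\bibitem{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem{JR} P. Jahnke, I. Radloff, Terminal Fano threefolds and their smoothings, \emph{Math. Z.} 269 (2011).
\bibitem{Kaw88} Y. Kawamata, Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces, \emph{Ann. of Math.} 127 (1988).
\bibitem{Kaw92} Y. Kawamata, Boundedness of $\bQ$-Fano threefolds, \emph{Contemp. Math.} 131 (1992).
\bibitem{KST} S. Kebekus, L. Sol\'a Conde, M. Toma, Rationally connected foliations after Bogomolov and McQuillan, \emph{J. Algebraic Geom.} 16 (2007).
\bibitem{KT} A. Kresch, Yu. Tschinkel, Cohomology of finite subgroups of the plane Cremona group, arXiv:2203.01876.
\bibitem{Kry} I. Krylov, Families of embeddings of the alternating group of rank 5 into the Cremona group, arXiv:2005.07354.
\bibitem{KPS} A. Kuznetsov, Yu. Prokhorov, C. Shramov, Hilbert schemes of lines and conics and automorphism groups of Fano threefolds, \emph{Jpn. J. Math.} 13 (2018).
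\bibitem{Muk88} S. Mukai, Finite groups of automorphisms of K3 surfaces and the Mathieu group, \emph{Invent. Math.} 94 (1988).
\bibitem{Muk92} S. Mukai, Fano 3-folds, \emph{London Math. Soc. Lecture Note Ser.} 179 (1992).
\bibitem{Nam} Y. Namikawa, Smoothing Fano 3-folds, \emph{J. Algebraic Geom.} 6 (1997).
\bibitem{NS} Y. Namikawa, J. Steenbrink, Global smoothing of Calabi--Yau threefolds, \emph{Invent. Math.} 122 (1995).
\bibitem{PZ} A. Pinardin, Zh. Zhang, $\fA_5$-equivariant geometry of quadric threefolds, arXiv:2508.11496.
\bibitem{Pro12} Yu. Prokhorov, Simple finite subgroups of the Cremona group of rank 3, \emph{J. Algebraic Geom.} 21 (2012).
\bibitem{Pro13} Yu. Prokhorov, $G$-Fano threefolds, I and II, \emph{Adv. Geom.} 13 (2013).
\bibitem{Pro21} Yu. Prokhorov, Equivariant minimal model program, \emph{Russian Math. Surveys} 76 (2021).
\bibitem{PCS} V. Przyjalkowski, I. Cheltsov, C. Shramov, Hyperelliptic and trigonal Fano threefolds, \emph{Izv. Math.} 69 (2005).
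\bibitem{PS} V. Przyjalkowski, C. Shramov, Double quadrics with large automorphism groups, \emph{Proc. Steklov Inst. Math.} 294 (2016).
\bibitem{RS} G. V. Ravindra, V. Srinivas, The Grothendieck--Lefschetz theorem for normal projective varieties, \emph{J. Algebraic Geom.} 15 (2006).
\bibitem{RY} Z. Reichstein, B. Youssin, Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties, with an appendix by J. Koll\'ar and E. Szab\'o, \emph{Canad. J. Math.} 52 (2000).
\bibitem{Reid} M. Reid, Young person's guide to canonical singularities, \emph{Proc. Sympos. Pure Math.} 46 (1987).
\bibitem{Sar} V. Sarkisov, On conic bundle structures, \emph{Math. USSR-Izv.} 20 (1983).
\bibitem{Sch} F.-O. Schreyer, Geometry and algebra of prime Fano 3-folds of genus 12, \emph{Compositio Math.} 127 (2001).
\bibitem{Shin} K.-H. Shin, 3-dimensional Fano varieties with canonical singularities, \emph{Tokyo J. Math.} 12 (1989).
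\bibitem{Ste} J. Steenbrink, Vanishing theorems on singular spaces, \emph{Ast\'erisque} 130 (1985).
\end{thebibliography}
\end{document}
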